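\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sym}{\mathsf{S}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Finite-time blow-up for the multi-species SKT system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Classical solutions of the Shigesada--Kawasaki--Teramoto (SKT) cross-diffusion system with two competing species were recently shown to be global and bounded in every space dimension. In this work, we prove that this fails for a larger number of species, already in dimension two. We construct a matrix of positive self- and cross-diffusion coefficients such that, on every smooth bounded planar domain, and for all linear diffusion rates and Lotka--Volterra terms, some smooth positive solution of the Neumann problem becomes unbounded in finite time. The proof is by hand, but relies on two ideas from computer-assisted proofs for nonlinear diffusion: a fixed point argument with an approximate inverse adapted to $\Delta\Phi(u)$, and the rewriting of non-polynomial diffusion terms as quadratic differential-algebraic equations.
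\end{abstract}

\section{Introduction}

\subsection{Context}

The SKT model~\cite{SKT79} describes populations whose individuals move faster where the habitat is crowded. For $n$ species with densities $u=(u_1,\ldots,u_n)$ on a smooth bounded domain $\Omega\subset\R^N$, it reads
\begin{align}
\label{eq:SKT}
\left\{
\begin{aligned}
&\partial_t u_i=\Delta\left(d_iu_i+\Phi_i(u)\right)+R_i(u) \qquad &&\text{in }\Omega,\\
&\partial_\nu u_i=0 &&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{align}
where $d_i>0$, $a_{ij}\geq 0$ and
\begin{align}
\label{eq:Phi}
\Phi_i(u)=u_i\sum_{j=1}^n a_{ij}u_j,\qquad R_i(u)=u_i\Big(\beta_{i0}-\sum_{j=1}^n\beta_{ij}u_j\Big).
\end{align}
Smooth positive data generate a unique local classical solution~\cite{Ama90}. Whether this solution is global is a basic question about the model, see e.g.~\cite{Ni98}.

For two competing species, global existence was first obtained under restrictions on the coefficients or on the dimension~\cite{Yag93,LNW98,HNP15,LW15,BDD25}. Bai, Guo and Zhou~\cite{BGZ26} have now removed these restrictions: if $n=2$, $\beta_{12},\beta_{21}\geq0$ and $\beta_{11},\beta_{22}>0$, then nonnegative classical solutions are global and bounded, for every $N$.

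Much less is known for more species. Global weak solutions exist under a detailed balance or weak cross-diffusion condition~\cite{CDJ18}, or under a triangle condition when $n=3$~\cite{DH26}. Partial regularity is available for bounded solutions of systems with a suitable entropy~\cite{BRZ22}. General parabolic systems can develop singularities~\cite{SJ95}, even in the plane~\cite{Moo17}, but the coefficients in these examples are functions tailored to a prescribed solution. In~\eqref{eq:Phi} one can only choose finitely many nonnegative diffusion constants. To our knowledge, the global existence of classical solutions of~\eqref{eq:SKT} for an arbitrary number of species has remained open in dimensions two and three. We answer this question in the negative.

\subsection{Fixed point methods for nonlinear diffusion}
\label{sec:ideas}

Our approach is modeled on the work of Breden~\cite{Bre21}, where numerical solutions of $\Delta\Phi(u)+R(u)=0$ are validated by a Newton--Kantorovich argument. We borrow two ideas from it.
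\begin{enumerate}
\item The linearization at $\bar u$ is inverted, up to a compact error, by inverting the constant coefficient operator and then multiplying by $D\Phi(\bar u)^{-1}$. What remains is a finite dimensional problem.
\item A non-polynomial diffusion term can be made quadratic by adding unknowns which satisfy algebraic equations. These equations are kept as they are in the fixed point argument.
\end{enumerate}

The second idea fits the SKT system well, because a fast species enforces an algebraic equation. Let $p$ be a linear combination of all the densities, and let $b$ be large. If
\begin{align*}
\partial_tu^\pm=\Delta\left(pu^\pm+bu^+u^-\right),
\end{align*}
then $v=u^+-u^-$ solves $\partial_tv=\Delta(pv)$ exactly, while $u^+u^-$ is nearly constant. Similarly, a species $w$ with $\partial_t w=\Delta(pw+bw\sum_lu_l^+)$ is nearly a constant multiple of $1/\sum_lu_l^+$. With enough species of these two kinds, we can imitate a system
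\begin{align}
\label{eq:red}
\partial_tv=\Delta\left(P(v)v\right),\qquad v\in\R^3,
\end{align}
having a bounded singular solution. Since $b$ is finite, the ``constants'' in the algebraic equations drift slowly as the singularity forms. We arrange for all of them to increase at the same rate, and this makes the densities blow up.

Several other ingredients have precedents. Reading off the nonlinearity from an injective profile is the method of~\cite{SJ95,Moo17}. The cancellation in $u^+-u^-$ is well known for two species~\cite{Kut21,BGZ26}. Assembling a blow-up mechanism from elementary quadratic interactions is in the spirit of~\cite{Tao16}, and our approximation step resembles the one for neural networks~\cite{Cyb89}. The removal of finitely many unstable modes in the last step is classical~\cite{BK94,MZ97}.

\subsection{Application to the blow-up problem}

Our main result is Theorem~\ref{th:main}. For every large enough $n$ and every small enough $\gamma>0$, it provides a matrix $(a_{ij})$ with the following property. For every smooth bounded $\Omega\subset\R^2$, every $x_0\in\Omega$ and all coefficients $d_i$ and $\beta_{ij}$, system~\eqref{eq:SKT} has a smooth solution on some interval $[0,T)$ such that, for all $i$,
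\begin{align}
\label{eq:rate}
C^{-1}\leq\left(T-t+|x-x_0|^{2+\gamma}\right)^{\frac{\gamma}{2+\gamma}}u_i(x,t)\leq C\qquad\text{on }\overline\Omega\times[0,T).
\end{align}
Let us comment on the scope of this statement.
\begin{itemize}
\item All the $a_{ij}$ are positive, including the self-diffusion coefficients. The solution stays away from zero, and the densities themselves become unbounded.
\item The blow-up is caused by diffusion. The reaction terms may be absent, or competitive and arbitrarily strong.
\item The same matrix gives blow-up on smooth bounded domains of revolution in every dimension $N\geq3$ (Corollary~\ref{cor:N}). We do not treat $N=1$.
\item The number of species comes from an approximation argument, and we do not estimate it. We also make no claim about matrices satisfying detailed balance, or about the stability of the blow-up.
\end{itemize}

We study the reduced system~\eqref{eq:red} in Section~\ref{sec:red}. In Section~\ref{sec:SKT} we turn its singular solution into a self-similar solution of $\partial_tu=\Delta\Phi(u)$. Section~\ref{sec:dom} adds the linear diffusion, the reaction terms and the boundary. One linear estimate is proved in the Appendix.

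\section{A reduced system first}
\label{sec:red}

\subsection{Notations and function spaces}
\label{sec:not}

We use polar coordinates $(r,\vartheta)$ for $y\in\R^2$, and write $s=\log r$, $B_\rho=\{r<\rho\}$ and $\D=\frac12y\cdot\nabla$. The function $V(x/\sqrt{-t})$ solves~\eqref{eq:red} for $t<0$ if and only if $\Delta(P(V)V)=\D V$.

We fix a smooth radial weight $m$, with $m=1$ for $r\leq1/2$ and $m=r$ for $r\geq2$, such that $\log m$ is convex in $s$. We set
\begin{align*}
\mm=\partial_s\log m\in[0,1],\qquad \chi=\frac1{2\pi}\Delta\log m .
\end{align*}
Then $\chi\geq0$ is supported in $\overline B_2$, $\int_{B_r}\chi=\mm(r)$ and $\int\chi=1$. For $k\in\{0,2\}$, let
\begin{align*}
|h|_k=\sup_{y\in\R^2}\left\Vert h(y+m(y)\,\cdot)\right\Vert_{C^{k,1/2}(B_{1/4})},
\end{align*}
and let $\Y$ and $\X$ be the Banach spaces defined by the norms
\begin{align*}
\Vert g\Vert_\Y=|m^2g|_0,\qquad \Vert h\Vert_\X=|h|_2+\Vert\D h\Vert_\Y .
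\end{align*}
The space $\X$ is an algebra, on which smooth functions act smoothly by composition. Its elements converge uniformly in $\vartheta$ as $r\to\infty$, because $r\partial_rh=O(r^{-2})$. We also have
\begin{align}
\label{eq:div}
\Vert\Delta h\Vert_\Y+\sup_{L>0}\Big|\int_{B_L}\Delta h\Big|\leq C|h|_2 .
\end{align}

A function is \emph{even} if it is even in both $y_1$ and $y_2$, and $\Sym h=\frac14\sum h(\pm y_1,\pm y_2)$ is the even part of $h$. We denote by $\X_{sym}\subset\X^3$ and $\Y_{sym}\subset\Y^3$ the subspaces of triples $(h_0,h_1,h_2)$ having the same parities as $(1,y_1,y_2)$.

The next lemma, proved in Appendix~\ref{sec:app}, provides our substitute for $\Delta^{-1}$.

\begin{lemma}
\label{lem:OU}
Let $L\geq4$, and let $b\in C^1(\R^2)$ satisfy $C_0^{-1}\leq b\leq C_0$ and $m|\nabla b|\leq C_0$. For every $g\in\Y$, there is a unique $(H,\lambda)\in\X\times\R$ such that $H(0)=0$ and
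\begin{align*}
\Delta H-L^{-2}b\,\D H=g-\lambda\chi .
\end{align*}
Writing $\Vert H\Vert_L=(\log L)^{-2}|H|_2+L^{-2}\Vert\D H\Vert_\Y$, we have
\begin{align}
\label{eq:OU}
\Vert H\Vert_L+L^{-2}\int_{B_L}|\D H|+\Big|\lambda-\int_{B_L}g\Big|\leq C\Vert g\Vert_\Y,
\end{align}
where $C$ depends only on $C_0$.
\end{lemma}

Taking $L=4$ and $b=16$, we see that the kernel of $\Delta-\D:\X\to\Y$ consists of the constants, and that its range is $\{g:\int ge^{-r^2/4}=0\}$. This operator is therefore Fredholm of index $0$ in each parity class.

\subsection{A starting profile}

We first build a scalar linear equation with three bounded self-similar solutions which, taken together, determine the position $y$.

\begin{proposition}
\label{prop:base}
There exist $r_*>0$, a smooth radial function $\bar p$ with $\bar p>1$ in $B_{r_*}$ and $\bar p=1$ elsewhere, and a smooth nonvanishing map
\begin{align*}
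\bar V=\left(f_0(r),f_1(r)\cos\vartheta,f_1(r)\sin\vartheta\right)\in\X_{sym},
\end{align*}
such that $\Delta(\bar p\bar V)=\D\bar V$ and the following holds.
\begin{enumerate}
\item[(i)] $f_0(0)<0$, $f_1'(0)>0$, and $f_1>0$ on $(0,\infty)$.
\item[(ii)] As $r\to\infty$, $\bar V\to\Gamma(\vartheta):=(1,\cos\vartheta,\sin\vartheta)$ and $r^2\D\bar V\to\Gamma''(\vartheta)$, uniformly.
\item[(iii)] $\bar V/|\bar V|$ is a diffeomorphism from $\R^2$ onto $\mathcal O=\{e\in\mathbb S^2:\ e_0<(e_1^2+e_2^2)^{1/2}\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a radial $p>0$, the function $h=f(r)\cos(\ell\vartheta)$ solves $\Delta(ph)=\D h$ if and only if $q=pf$ satisfies $q_{ss}-\ell^2q=\frac12r^2f_s$. For $\ell\in\{0,1\}$, let $\omega_\ell=\sqrt{4-\ell^2}$ and define $\zeta$ by $\omega_\ell^2\zeta=f-2r^{-2}(q_s+2q)$. Then
\begin{align*}
\zeta_s=2r^{-2}q,\qquad \zeta_{ss}+c\,\zeta_s+\omega_\ell^2\zeta=0,\qquad c=4-\frac{r^2}{2p}.
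\end{align*}
The angle $\phi_\ell=\arg(\zeta_s+i\omega_\ell\zeta)$ determines $q$ up to a constant factor, and solves
\begin{align}
\label{eq:angle}
\partial_s\phi_\ell=\omega_\ell+\frac c2\sin2\phi_\ell .
\end{align}
The zeros of $q$ correspond to $\phi_\ell\in\frac\pi2+\pi\Z$, and these values can only be crossed upwards.

If $p$ is a constant $p_\infty$, we have solutions which are bounded at infinity: $f=1$ for $\ell=0$, and $f=E(r/\sqrt{p_\infty})$ for $\ell=1$, where
\begin{align*}
E(r)=\frac1{\sqrt\pi}\int_0^\infty e^{-\xi}\xi^{-1/2}\left(1+4\xi r^{-2}\right)^{1/2}d\xi=1+r^{-2}+O(r^{-4})
\end{align*}
is $r/2$ times the Tricomi function $U(\frac12,2,r^2/4)$. Their angles $\phi_\ell^{ext}$ depend only on $r/\sqrt{p_\infty}$, and tend to $\pi/2$ from below. We fix $p_\infty\in(0,1/8)$ such that $1<\phi^{ext}_\ell<\pi/2$ for $r\geq1$.

For $(S,S')\in[0,30]\times[0,2]$, consider
\begin{align*}
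p=\begin{cases}
1& s\leq0,\\
r^2&0<s\leq S,\\
r^2/8&S<s\leq S+S',\\
p_\infty& s>S+S'.
\end{cases}
\end{align*}
On the first three intervals we have $c\geq7/2$, $c=7/2$ and $c=0$ respectively. Let $\phi_\ell$ be the solutions of~\eqref{eq:angle} associated with $q=1$ (for $\ell=0$) and $q=r+O(r^3)$ (for $\ell=1$) near the origin. We set
\begin{align*}
M_0=(\phi_0-\pi-\phi_0^{ext})\big|_{s=S+S'},\qquad M_1=(\phi_1-\phi_1^{ext})\big|_{s=S+S'} .
\end{align*}

We have $\phi_1\to-\pi/3$ as $s\to-\infty$. Since $\sqrt3<7/4$, $\phi_1$ stays in $(-\pi/2,-\pi/4)$ for $s\leq S$. Hence $M_1<0$ if $S'=0$, and $M_1>2\sqrt3-\pi>0$ if $S'=2$. For $\ell=0$ we have $\zeta=\frac14-r^{-2}$ when $s\leq0$, so $-\pi/2<\phi_0<0$ at $s=0$. Moreover $\partial_s\phi_0\geq1/4$ on $(0,S)$. Hence $M_0<4-\pi-1<0$ if $S=0$, and $M_0>\frac{30}4-2\pi>0$ if $S=30$.

We now mollify $p$ in the variable $s$, with a kernel which is positive exactly on $(-\delta,\delta)$, and evaluate $M_0,M_1$ at $S+S'+\delta$. As $\delta\to0$, the coefficient $c$ stays locally bounded and converges in $L^1_{loc}$, uniformly in $(S,S')$. The four strict signs thus persist for small $\delta$, and the Poincar\'e--Miranda theorem gives a common zero of $M_0$ and $M_1$.

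For these parameters, the regular solutions $f_0$ and $f_1$ are multiples of the exterior ones for $s\geq S+S'+\delta$. The values of the angles show that $f_1$ has no positive zero and that $f_0$ has exactly one, which is simple. We normalize $f_0(\infty)=f_1(\infty)=1$, and rescale $y$ so that $p$ becomes $\bar p=p(\sqrt{p_\infty}\,\cdot)/p_\infty$. This gives everything but (iii).

With $w=\exp(-\int_0^r\rho/(2\bar p)\,d\rho)$, we have the symmetric form
\begin{align}
\label{eq:sa}
\LL_0h:=\Delta(\bar ph)-\D h=\frac1w\,\mathrm{div}\left(w\nabla(\bar ph)\right)+\frac{r\bar p'}{2\bar p^2}\,\bar ph .
\end{align}
Therefore $W=rw(q_0'q_1-q_0q_1')$, where $q_\ell=\bar pf_\ell$, satisfies $W'=-wq_0q_1/r$. It vanishes at $0$ and at infinity, and first increases, then decreases. So $W>0$, and $f_0/f_1$ increases from $-\infty$ to $1$ with a positive derivative. Together with (i), this proves (iii).
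\end{proof}

By (iii), every smooth compactly supported function of $y$ can be written as $\psi(\bar V)$, where $\psi$ is smooth on $\R^3\setminus\{0\}$ and homogeneous of degree $0$, and $\psi|_{\mathbb S^2}$ has compact support in $\mathcal O$. In particular $\bar p=\bar P(\bar V)$, with $\bar P-1\geq0$ of this form, and $\bar V$ is a profile for~\eqref{eq:red} with $P=\bar P$.

\subsection{The fixed point problem}

We will use the following version of the Newton--Kantorovich theorem three times. Our problems are underdetermined, so $A$ is an approximate right inverse, whereas a left inverse is used in~\cite{Bre21}.

\begin{theorem}
\label{th:NK}
Let $F$ be a $C^2$ map between Banach spaces, defined on the closed ball of center $\bar x$ and radius $r^*$, and let $A$ be a bounded linear operator. Assume that, for all $x$ in this ball,
\begin{align*}
\Vert F(\bar x)\Vert\leq Y,\qquad \Vert I-DF(\bar x)A\Vert\leq Z_1,\qquad \Vert A\Vert^2\Vert D^2F(x)\Vert\leq Z_2 .
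\end{align*}
If $Z_1+2YZ_2\leq1/2$ and $2Y\Vert A\Vert\leq r^*$, then $F$ has a zero $x^*$ with $\Vert x^*-\bar x\Vert\leq2Y\Vert A\Vert$, and $DF(x^*)$ has a bounded right inverse.
\end{theorem}

\begin{proof}
The map $T(g)=g-F(\bar x+Ag)$ satisfies $\Vert T(0)\Vert\leq Y$, and $\Vert DT(g)\Vert\leq1/2$ for $\Vert g\Vert\leq2Y$. It thus has a fixed point $g$ in that ball. At $x^*=\bar x+Ag$ we have $\Vert I-DF(x^*)A\Vert\leq1/2$, which gives the right inverse.
\end{proof}

Given smooth functions $\psi_0,\ldots,\psi_k$ on $\R^3\setminus\{0\}$, we consider, for $V$ close to $\bar V$ in $\X_{sym}$ and $\tau\in\R^k$,
\begin{align}
\label{eq:Fred}
F^{red}(V,\tau)=\Delta\left(\Sym[P_\tau(V)]\,V\right)-\D V\in\Y_{sym},\qquad P_\tau=\psi_0+\sum_{a=1}^k\tau_a\psi_a .
\end{align}
The parameters $\tau$ supply the finite dimensional part of the inverse. Let $\bar\tau=(1,\ldots,1)$.

\begin{lemma}
\label{lem:onto}
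Let $\psi_0=1$. There are nonnegative $\psi_1,\ldots,\psi_k$, homogeneous of degree $0$ and whose restrictions to $\mathbb S^2$ have compact support in $\mathcal O$, such that $P_{\bar\tau}=\bar P$ and $DF^{red}(\bar V,\bar\tau)$ has a bounded right inverse.
\end{lemma}

\begin{proof}
If $P_{\bar\tau}=\bar P$, the derivative with respect to $V$ is
\begin{align*}
\LL h=\Delta(Bh)-\D h,\qquad B=\bar p\,I+\bar V\otimes\nabla\bar P(\bar V).
\end{align*}
By homogeneity $\nabla\bar P(\bar V)\cdot\bar V=0$, so $B$ is invertible and $B\bar V=\bar p\bar V$. Moreover $B=I$ outside $B_{r_*}$. Following the first idea of Section~\ref{sec:ideas}, we write
\begin{align*}
\LL(B^{-1}h)=(\Delta-\D)h+\D\left((I-B^{-1})h\right).
\end{align*}
The last term is compact, so $\LL:\X_{sym}\to\Y_{sym}$ is Fredholm. In the same way, the scalar operator $\LL_0$ of~\eqref{eq:sa} has index $0$ in each parity class.

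The kernel of $\LL_0$ is spanned by $\bar V_0,\bar V_1,\bar V_2$. Indeed, each Fourier mode has only one solution which is regular at the origin, up to a factor. For $\ell\geq2$, the regular solution $q\sim r^\ell$ satisfies
\begin{align*}
\left(rw(q'q_1-qq_1')\right)'=(\ell^2-1)\,wqq_1/r .
\end{align*}
Thus $q$ stays positive, and this Wronskian is positive and increasing. For an element of $\X$ it would tend to $0$ at infinity, so these modes do not contribute.

By~\eqref{eq:sa}, the range of $\LL_0$ in the parity class of $\bar V_j$ is therefore $\{g:\int g\xi_j=0\}$, where $\xi_j=w\bar p\bar V_j$. The adjoint equation reads $\bar p\Delta\xi_j=-\xi_j-\D\xi_j$. Hence, as $y\to0$,
\begin{align*}
\bar V_0\Delta\xi_0\to-f_0(0)^2,\qquad \bar V_j\Delta\xi_j=-\left(\tfrac32f_1'(0)^2+o(1)\right)y_j^2\quad(j=1,2).
\end{align*}
These three even functions are linearly independent on $B_{r_*}$. Consequently, every $g\in\Y_{sym}$ is of the form $\LL_0h+\Delta(\tilde\varphi\bar V)$, with $h\in\X_{sym}$ and $\tilde\varphi\in C_c^\infty(B_{r_*})$ even. Equivalently,
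\begin{align*}
g=\LL h+\Delta(\varphi\bar V),\qquad\varphi=\tilde\varphi-\nabla\bar P(\bar V)\cdot h .
\end{align*}

The function $\varphi$ is even, of class $C^2$, and supported in $\overline B_{r_*}$. It is thus a $C^2$ limit of even functions of $C_c^\infty(B_{r_*})$. Since $\Delta(\varphi\bar V)=\LL(\varphi\bar V/\bar p)+\D(\varphi\bar V/\bar p)$, the class of $\Delta(\varphi\bar V)$ modulo the range of $\LL$ depends continuously on $\varphi\in C^2$. The quotient is finite dimensional, so it is spanned by the classes of $\Delta(\varphi_a\bar V)$ for some even $\varphi_1,\ldots,\varphi_l\in C_c^\infty(B_{r_*})$, $l\geq1$.

We may assume $|\varphi_a|\leq\bar p-1$. We then define the $\psi_a(\bar V)$ to be the $k=2l$ functions $(\bar p-1\pm\varphi_a)/k$. Their sum is $\bar p-1$, and $DF^{red}(\bar V,\bar\tau)$ is Fredholm and onto.
\end{proof}

\subsection{Algebraic building blocks}

We now approximate the $\psi_a$ by the functions that fast species can produce. Let
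\begin{align*}
\sigma(z)=\tfrac12\big(z+\sqrt{z^2+4}\big),\qquad\text{so that}\quad\sigma(z)\sigma(-z)=1,\quad\sigma(z)-\sigma(-z)=z .
\end{align*}
We call \emph{ramp} a function $v\mapsto\sigma(\theta\cdot v)$ on $\R^3$, and \emph{gate} the reciprocal of a finite sum of ramps. For $V\in\X^3$ and $G$ smooth, let
\begin{align*}
\mathcal I(G,V)=\limsup_{L\to\infty}\frac1{\log L}\int_{B_L}\D\left[G(V)\right].
\end{align*}
The sign of this number will decide in which direction the constant in the corresponding algebraic equation drifts.

Let $\mathcal N_\delta$ be the set of all $V\in\X_{sym}$ such that $\Vert V-\bar V\Vert_\X\leq\delta$ and $\int_{B_L}\D V$ is bounded as $L\to\infty$. A ramp $G$ is \emph{$\delta$-good} if $\mathcal I(G,V)<0$ for all $V\in\mathcal N_\delta$. A gate is \emph{$\delta$-good} if this inequality holds for the gate and for each of its ramps.

\begin{lemma}
\label{lem:net}
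There is $\delta>0$ such that each of the functions $\psi_0,\ldots,\psi_k$ of Lemma~\ref{lem:onto} is a limit, in $C^\infty_{loc}(\R^3\setminus\{0\})$, of linear combinations of $\delta$-good ramps and gates with positive coefficients.
\end{lemma}

\begin{proof}
\emph{Step 1: a limit formula.} Consider a sequence of smooth functions $G_j$, and $V_j\in\mathcal N_{\delta_j}$ with $\delta_j\to0$. Assume that there are $c_j>0$ and $z_j\in\R^3$ such that the fields $\Xi_j=c_j(\nabla G_j-z_j)$ are uniformly bounded near the circle $\Gamma$, and converge uniformly to a continuous field $\Xi$ near all but finitely many of its points. Then
\begin{align}
\label{eq:lim}
c_j\,\mathcal I(G_j,V_j)\longrightarrow\int_0^{2\pi}\Xi(\Gamma)\cdot\Gamma''\,d\vartheta .
\end{align}
Indeed, $z_j$ does not contribute to $\mathcal I$, because $\int_{B_L}\D V_j$ is bounded. If $\Gamma_j$ is the limit of $V_j$ at infinity, Proposition~\ref{prop:base}(ii) shows that the left-hand side equals $\int\Xi_j(\Gamma_j)\cdot\Gamma''+O(\delta_j)$. Since $\Gamma_j\to\Gamma$ uniformly, dominated convergence gives~\eqref{eq:lim}.

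\emph{Step 2: ramps.} We say that $\theta\in\R^3$ is \emph{generic} if $\phi=\theta\cdot\Gamma$ is not constant and has no double zero. This excludes only a line and a circular cone. Let $\theta'$ tend to a generic $\theta$, and let $M\to\infty$. The limit in~\eqref{eq:lim} is negative in each of the following cases.
\begin{itemize}
\item For $G=\sigma(M^{-1}\theta'\cdot v)$, we have $4M^2(\nabla G-\frac{\theta'}{2M})\to(\theta\cdot v)\theta$. The limit is $-\int\phi'^2$.
\item For $G=\sigma(M\theta'\cdot v)$ with $\phi$ changing sign, we have $M^{-1}\nabla G\to\mathbf 1_{\theta\cdot v>0}\,\theta$. The limit is $\int_{\phi>0}\phi''$.
\item For $G=\sigma(M\theta'\cdot v)$ with $\phi<0$, we have $M\nabla G\to\theta/(\theta\cdot v)^2$. The limit is $2\int\phi'^2/\phi^3$. The case $\phi>0$ reduces to this one, since $\sigma(z)=z+\sigma(-z)$.
\end{itemize}
Arguing by contradiction, there is $\delta>0$, depending on $\theta$, such that these ramps are $\delta$-good whenever $|\theta'-\theta|<\delta$ and $M>1/\delta$. As $\sigma(M^{-1}\theta\cdot v)\to1$, this settles the case of $\psi_0$.

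\emph{Step 3: gates.} For $\Theta=(\theta_1,\ldots,\theta_5)\in(\R^3)^5$, let
\begin{align*}
G_{M,\Theta}(v)=\Big(\sigma(M^{-1}\theta_1\cdot v)+\sum_{l=1}^5\sigma(M\theta_l\cdot v)\Big)^{-1}.
\end{align*}
As $M\to\infty$, this gate converges in $L^1_{loc}$ to the indicator function of $\{v:\theta_l\cdot v<0\text{ for all }l\}$.

Fix $e\in\mathcal O$. It lies outside the closed convex cone generated by $\Gamma$, so there is a generic $\theta_1$ with $\theta_1\cdot\Gamma>0>\theta_1\cdot e$. We choose a basis $(e',e'')$ of $e^\perp$ made of generic vectors, and set $\Theta_e=(\theta_1,e',-e',e'',-e'')$. When $\Theta\to\Theta_e$ and $M\to\infty$, Step 1 applies to $M\nabla G_{M,\Theta}$, with $\Xi=\nabla\big(1/\sum_l(\theta_l\cdot v)_+\big)$. Writing $\phi_l=\theta_l\cdot\Gamma$ for the entries of $\Theta_e$, the limit is
\begin{align*}
-\int_0^{2\pi}\frac{\sum_l\mathbf 1_{\phi_l>0}\,\phi_l''}{\left(\sum_l(\phi_l)_+\right)^2}\,d\vartheta .
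\end{align*}
We take $e'$ and $e''$ so short that this is close to $-2\int\phi_1'^2/\phi_1^3$, hence negative. Together with Step 2, we get $\delta_e>0$ such that $G_{M,\Theta}$ is $\delta_e$-good whenever $|\Theta-\Theta_e|<\delta_e$ and $M>1/\delta_e$.

\emph{Step 4: approximation.} Near $e$, we use the coordinates $(e'\cdot v,\,e''\cdot v)/(e\cdot v)$ on the set of rays. For small $x_1<x_2$ and $x_3<x_4$, the cone over the rectangle $(x_1,x_2)\times(x_3,x_4)$ is the set $\{\theta_l\cdot v<0\text{ for all }l\}$ associated with
\begin{align*}
\Theta=\left(\theta_1,\ e'-x_2e,\ -e'+x_1e,\ e''-x_4e,\ -e''+x_3e\right).
\end{align*}
Approximating by step functions, we find a conical neighborhood $\mathcal C_e$ of $e$ with the following property. Every smooth $0$-homogeneous $\psi\geq0$ supported in $\mathcal C_e$ is an $L^1_{loc}$ limit of positive combinations of gates $G_{M,\Theta}$ with $|\Theta-\Theta_e|<\delta_e/2$ and $M>1/\delta_e$.

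To upgrade the convergence, let $\mathcal MG(v)=\int G(Qv)\rho(Q)\,dQ$, where $\rho$ is a smooth probability density on $3\times3$ matrices, supported near the identity. For $v\neq0$ the map $Q\mapsto Qv$ is onto. So $\mathcal M$ has a smooth kernel, and it maps $L^1_{loc}$ continuously into $C^\infty_{loc}(\R^3\setminus\{0\})$. Moreover $\mathcal M\psi\to\psi$ in the latter space as the support of $\rho$ shrinks. Finally $G_{M,\Theta}(Qv)=G_{M,Q^T\Theta}(v)$, so $\mathcal MG_{M,\Theta}$ is a $C^\infty_{loc}$ limit of Riemann sums, which are positive combinations of $\delta_e$-good gates. This proves the claim for $\psi$.

We conclude by covering the supports of $\psi_1,\ldots,\psi_k$ with finitely many $\mathcal C_e$, using a partition of unity on the sphere, and taking the smallest of the corresponding values of $\delta$.
\end{proof}

\subsection{Result for the reduced system}

\begin{theorem}
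\label{th:red}
There exist
\begin{itemize}
\item ramps $G_j=\sigma(\theta_j\cdot v)$, $1\leq j\leq J$,
\item gates $G_i=1/\sum_{j\in J_i}G_j$, $J<i\leq K$, where $J_i\subset\{1,\ldots,J\}$,
\item affine functions $c_1,\ldots,c_{K+J}$ on $\R^k$, and a point $(V^*,\tau^*)\in\X_{sym}\times\R^k$,
\end{itemize}
with the following properties. Set $G_{K+j}=\sigma(-\theta_j\cdot v)$ for $j\leq J$, and define $F^{red}$ by~\eqref{eq:Fred} with $P_\tau=\sum_{i=1}^{K+J}c_i(\tau)G_i$. Then $F^{red}(V^*,\tau^*)=0$, $DF^{red}(V^*,\tau^*)$ has a bounded right inverse, all the $c_i(\tau^*)$ are positive, and
\begin{align}
\label{eq:sign}
\mathcal I(G_i,V^*)<0,\qquad1\leq i\leq K .
\end{align}
\end{theorem}

\begin{proof}
We replace $\psi_0,\ldots,\psi_k$ by approximations given by Lemma~\ref{lem:net}. We list, with repetitions, all the ramps and gates which occur, including the ramps inside the gates. We then add a very small positive multiple of $\sum_{i\leq K+J}G_i$ to the approximation of $\psi_0$. All the $c_i(\tau)$ are now positive when the $\tau_a$ are.

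We apply Theorem~\ref{th:NK} at $(\bar V,\bar\tau)$, with the fixed right inverse $A$ of Lemma~\ref{lem:onto}. The range of $\bar V$ is relatively compact in $\R^3\setminus\{0\}$. Hence, as the approximations improve, $Y$ and $Z_1$ tend to $0$, while $Z_2$ stays bounded on a fixed small ball. We get zeros $(V^*,\tau^*)$ converging to $(\bar V,\bar\tau)$. By the equation and~\eqref{eq:div}, $\int_{B_L}\D V^*$ is bounded. Since $\delta$ does not depend on the accuracy of the approximation, we eventually have $V^*\in\mathcal N_\delta$, which gives~\eqref{eq:sign}.
\end{proof}

The objects of Theorem~\ref{th:red} are fixed from now on, and all constants may depend on them.

\section{Self-similar solutions of the SKT system}
\label{sec:SKT}

\subsection{The profile equation}

Since $\Phi$ is quadratic, we look for a solution of $\partial_tu=\Delta\Phi(u)$ on $\R^2\times(-\infty,0)$ of the form
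\begin{align}
\label{eq:ss}
u_*(x,t)=(-t)^{-\alpha}\,\tilde U\big(x/(-t)^{\frac{1-\alpha}2}\big),
\end{align}
with $\alpha>0$ small. The equation becomes $\alpha\tilde U+\frac{1-\alpha}2\tilde y\cdot\nabla\tilde U=\Delta\Phi(\tilde U)$, where $\tilde y$ is the argument of $\tilde U$. In order to work in spaces which do not depend on $\alpha$, we set
\begin{align}
\label{eq:change}
\tilde y=m(y)^{-\alpha}y,\qquad\tilde U(\tilde y)=m(y)^{-2\alpha}U(y).
\end{align}
Since $\tilde y\cdot\nabla_{\tilde y}=(1-\alpha\mm)^{-1}\partial_s$, we obtain
\begin{align}
\label{eq:profile}
\D_\alpha U=\Delta_\alpha\Phi(U),
\end{align}
where
\begin{align*}
\D_\alpha=\frac{(1-\alpha)\D+\alpha(1-\mm)}{1-\alpha\mm},\qquad
\Delta_\alpha=\frac1{r^2}\left(T_\alpha^2+\partial_\vartheta^2\right),\qquad
T_\alpha=\frac{1}{1-\alpha\mm}\left(\partial_s-4\alpha\mm\right).
\end{align*}
We have $\D_\alpha=\D$ for $r\geq2$ and $\Delta_\alpha=\Delta$ for $r\leq1/2$. Recalling that $r^{-2}\partial_s\mm=2\pi\chi$, we get
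\begin{align}
\label{eq:pert}
\Vert(\D_\alpha-\D)h\Vert_\Y+\Vert(\Delta_\alpha-\Delta)h\Vert_\Y\leq C\alpha|h|_2,\qquad
\Vert\Delta_\alpha1+8\pi\alpha\chi\Vert_\Y\leq C\alpha^2 .
\end{align}

\subsection{From algebraic equations to a zero-finding problem}
\label{sec:F}

Let $L$ be large, and take
\begin{align*}
\alpha=\frac{\log L}{8\pi L^2}.
\end{align*}
The unknown is $x=(V,\tau,H,\kappa)\in\X_{sym}\times\R^k\times\X^K\times\R^K$, and each $H_i$ is measured with the norm $\Vert\cdot\Vert_L$ of Lemma~\ref{lem:OU}. We define positive functions $U_1,\ldots,U_{K+J}$ by the quadratic equations
\begin{align}
\label{eq:alg}
\left\{
\begin{aligned}
&U_j-U_{K+j}=\theta_j\cdot V,\qquad U_jU_{K+j}=1+L^{-2}H_j,\qquad&&1\leq j\leq J,\\
&U_i\sum_{j\in J_i}U_j=1+L^{-2}H_i,&&J<i\leq K .
\end{aligned}
\right.
\end{align}
Thus $U_i=\mathcal U_i(V,L^{-2}H)$, where $\mathcal U_i(v,h)$ is smooth for $|h|<1$ and $\mathcal U_i(v,0)=G_i(v)$. The $K\times K$ matrix $b_{ij}(v)=\partial_{h_j}\mathcal U_i(v,0)$ is lower triangular. Its diagonal entries are $((\theta_i\cdot v)^2+4)^{-1/2}$ for $i\leq J$ and $G_i(v)$ for $i>J$, so they are positive.

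With $p=\Sym\big[\sum_{i\leq K+J}c_i(\tau)U_i\big]$, we define $F=(F_0,\ldots,F_K)\in\Y_{sym}\times\Y^K$ by
\begin{align*}
F_0(x)&=\Delta_\alpha(pV)-\D_\alpha V,\\
F_i(x)&=\Delta_\alpha(L^2+H_i)-\kappa_i\left(\D_\alpha U_i-\Delta_\alpha(pU_i)\right),\qquad1\leq i\leq K .
\end{align*}

\begin{lemma}
\label{lem:back}
Assume that $F(x)=0$, and that all the $\kappa_i$ and $c_i(\tau)$ are positive. Then the $n_0=4(K+J)$ functions $U_i(\pm y_1,\pm y_2)$ solve~\eqref{eq:profile}, for some $\Phi$ of the form~\eqref{eq:Phi} in which all the $a_{ij}$ are positive.
\end{lemma}

\begin{proof}
By~\eqref{eq:alg}, the equations $F_i=0$ read
\begin{align*}
\D_\alpha U_j&=\Delta_\alpha\Big(U_j\Big(p+\frac{L^2}{\kappa_j}U_{K+j}\Big)\Big),&&1\leq j\leq J,\\
\D_\alpha U_i&=\Delta_\alpha\Big(U_i\Big(p+\frac{L^2}{\kappa_i}\sum_{j\in J_i}U_j\Big)\Big),&&J<i\leq K .
\end{align*}
Combining the first line with $\theta_j\cdot F_0=0$, we get the same equation with $U_j$ and $U_{K+j}$ exchanged. Since $p$ is even, each of the four reflected families satisfies these equations. Finally, $p$ is a linear combination of all the $n_0$ functions, with positive coefficients $c_i(\tau)/4$.
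\end{proof}

\subsection{Estimates for the fixed point argument}
\label{sec:bounds}

In this subsection, constants do not depend on $L$. We call a term \emph{negligible} if it is $O(L^{-2}\log^3L)$ in $\Y$, together with its first two derivatives with respect to $x$, uniformly for $x$ in bounded sets.

On such sets $|L^{-2}H|_2=O(L^{-2}\log^2L)$. Hence $U_i-G_i(V)$ and its first two derivatives in $x$ are $O(L^{-2}\log^2L)$ for the norm $|\cdot|_2$. On the other hand, $L^{-2}\D H$ is merely bounded in $\Y$, and the chain rule gives
\begin{align*}
\D U_i=\D[G_i(V)]+L^{-2}\sum_{j\leq i}b_{ij}(V)\D H_j+\text{negligible terms}.
\end{align*}
Together with~\eqref{eq:pert} and our choice of $\alpha$, this shows that $F-\hat F$ is negligible, where
\begin{align}
\label{eq:Fhat}
\begin{aligned}
\hat F_0(x)&=F^{red}(V,\tau),\\
\hat F_i(x)&=\Delta H_i-\chi\log L-\kappa_i\Big(g_i(V,\tau)+L^{-2}\sum_{j\leq i}b_{ij}(V)\D H_j\Big),
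\end{aligned}
\end{align}
and $g_i(V,\tau)=\D[G_i(V)]-\Delta\left(\Sym[P_\tau(V)]\,G_i(V)\right)$.

From now on, $g_i$ and $b_{ij}$ are evaluated at $(V^*,\tau^*)$. By~\eqref{eq:div} and~\eqref{eq:sign}, there are $C>c>0$ such that, for large $L$,
\begin{align}
\label{eq:mass}
-C\log L\leq\int_{B_L}g_i\leq-c\log L .
\end{align}

\subsubsection{The approximate solution and the bound $Y$}

We set
\begin{align*}
\bar\kappa_i=-\frac{\log L}{\int_{B_L}g_i}\in\left[C^{-1},c^{-1}\right].
\end{align*}
Let $g\mapsto(\mathcal H_ig,\lambda_i(g))$ be the linear solution operator of Lemma~\ref{lem:OU} for $b=\bar\kappa_ib_{ii}$. We construct $\bar H_1,\ldots,\bar H_K$ successively, in such a way that
\begin{align}
\label{eq:Hbar}
\Vert\bar H_i\Vert_L+L^{-2}\int_{B_L}|\D\bar H_i|=O(1).
\end{align}
Assume this is done for the indices $j<i$, and let
\begin{align*}
\tilde g_i=\bar\kappa_i\Big(g_i+L^{-2}\sum_{j<i}b_{ij}\D\bar H_j\Big).
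\end{align*}
This function is bounded in $\Y$. By~\eqref{eq:OU}, \eqref{eq:mass} and~\eqref{eq:Hbar},
\begin{align*}
\lambda_i(\tilde g_i)=-\log L+O(1),\qquad\lambda_i(g_i)\leq-c\log L+O(1).
\end{align*}
So there is $\epsilon_i=O(1/\log L)$ such that $\lambda_i(\tilde g_i+\epsilon_ig_i)=-\log L$. We take $\bar H_i=\mathcal H_i(\tilde g_i+\epsilon_ig_i)$, which satisfies~\eqref{eq:Hbar} by~\eqref{eq:OU}.

At $\bar x=(V^*,\tau^*,\bar H,\bar\kappa)$ we then have $\hat F_0(\bar x)=0$ and $\hat F_i(\bar x)=\epsilon_ig_i$. We can therefore take
\begin{align*}
Y=O(1/\log L).
\end{align*}

\begin{remark}
The term $\chi\log L$ in~\eqref{eq:Fhat} comes from the growth rate $\alpha$, which is common to all species. The sign condition~\eqref{eq:sign} is what allows us to balance it with a positive $\bar\kappa_i$, that is, with a positive cross-diffusion coefficient.
\end{remark}

\subsubsection{The operator $A$ and the bound $Z_1$}

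We take for $A$ a right inverse of $D\hat F(\bar x)$, which is a triangular operator. Given a right-hand side $f=(f_0,\ldots,f_K)$, we first obtain the increments $(V',\tau')$ from $f_0$, using the right inverse of Theorem~\ref{th:red}. Once $(H'_j,\kappa_j')$ are known for $j<i$, the $i$-th equation reads
\begin{align*}
\Delta H_i'-L^{-2}\bar\kappa_ib_{ii}\D H_i'=\tilde f_i+\kappa_i'\hat g_i,\qquad\hat g_i=g_i+L^{-2}\sum_{j\leq i}b_{ij}\D\bar H_j .
\end{align*}
Here $\tilde f_i$ depends linearly on $f_i$, $V'$, $\tau'$ and the $L^{-2}\D H_j'$ with $j<i$. By induction, $\Vert\tilde f_i\Vert_\Y\leq C\Vert f\Vert$, and so $|\lambda_i(\tilde f_i)|\leq C\Vert f\Vert\log L$. As above, $\hat g_i$ is bounded in $\Y$ and $\lambda_i(\hat g_i)\leq-c\log L+O(1)$. Hence
\begin{align*}
\kappa_i'=-\frac{\lambda_i(\tilde f_i)}{\lambda_i(\hat g_i)},\qquad H_i'=\mathcal H_i(\tilde f_i+\kappa_i'\hat g_i)
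\end{align*}
is a solution, with $|\kappa_i'|+\Vert H_i'\Vert_L\leq C\Vert f\Vert$. Since $F-\hat F$ is negligible, we get
\begin{align*}
\Vert A\Vert=O(1),\qquad Z_1=O(L^{-2}\log^3L).
\end{align*}

\subsubsection{The bound $Z_2$}

In~\eqref{eq:Fhat}, the terms $\Delta H_i-\chi\log L$ are affine and do not contribute to $D^2\hat F$. The other terms are fixed smooth functions of $V$, $\tau$, $\kappa$ and $L^{-2}\D H\in\Y^K$. Thus $Z_2=O(1)$ on the ball of center $\bar x$ and radius $1$.

\subsection{Result on the whole plane}

\begin{theorem}
\label{th:ss}
For every $n\geq n_0$ and every small enough $\gamma\in(0,1)$, there exist coefficients $a_{ij}>0$ and a classical solution $u_*$ of $\partial_tu=\Delta\Phi(u)$ on $\R^2\times(-\infty,0)$ such that
\begin{align*}
u_*(\ell x,\ell^{2+\gamma}t)=\ell^{-\gamma}u_*(x,t)\qquad\text{for all }\ell>0 .
\end{align*}
Moreover, with $\varrho=\max(|x|,|t|^{1/(2+\gamma)})$, we have for all $i$
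\begin{align}
\label{eq:ubounds}
u_{*,i}\geq C^{-1}\varrho^{-\gamma},\qquad|u_*|+\varrho|\nabla u_*|+\varrho^2|\nabla^2u_*|+\varrho^{2+\gamma}|\partial_tu_*|\leq C\varrho^{-\gamma}.
\end{align}
\end{theorem}

\begin{proof}
We choose $L$ such that $\gamma=2\alpha/(1-\alpha)$, so that $L\to\infty$ as $\gamma\to0$. By Section~\ref{sec:bounds}, Theorem~\ref{th:NK} gives a zero of $F$ at distance $O(1/\log L)$ from $\bar x$. For large $L$ the numbers $\kappa_i$ and $c_i(\tau)$ are positive. Lemma~\ref{lem:back} then provides a solution $U\in\X^{n_0}$ of~\eqref{eq:profile}, whose components are bounded below by a positive constant. We define $u_*$ by~\eqref{eq:ss} and~\eqref{eq:change}. The bounds on $u_*$ and its space derivatives follow from those on $U$, and the bound on $\partial_tu_*$ follows from the equation.

To add one more species, we split a component into two equal halves, and duplicate the corresponding row and column of $(a_{ij})$.
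\end{proof}

\section{Beyond self-similar solutions}
\label{sec:dom}

We now use $u_*$ as an approximate solution of the full problem~\eqref{eq:SKT}. No spectral information about $u_*$ is needed, because we are free to choose the initial data.

\subsection{Notations and parabolic estimates}

For positive $u$, the matrix $D\Phi(u)$ is conjugate, through $\mathrm{diag}(u)$, to the matrix with entries $\delta_{ij}\sum_la_{il}u_l+a_{ij}u_j$. By Gershgorin's theorem, its eigenvalues have real part at least $2\min_ia_{ii}u_i>0$.

Let $\mathcal T=W^{5/3}_6$, which embeds in $C^1$ in dimension two, and let
\begin{align*}
[h]_{O\times I}=\Vert h\Vert_{W^{2,1}_6(O\times I)}+\sup_{t\in I}\Vert h(t)\Vert_{\mathcal T(O)} .
\end{align*}
We use the following case of the $L^p$ theory of parabolic systems~\cite{Sol65,DHP07}. Let $O$ be a smooth bounded domain, and $I=(t_0,t_0+|I|)$ with $|I|\leq1$. Let $B(x,t)$ be a Lipschitz matrix, with $\nabla^2B$ bounded, whose spectrum stays in a compact subset of $\{\mathrm{Re}>0\}$. Then the Neumann problem for $\partial_th-\Delta(Bh)=f$, with compatible initial data, has a unique solution, and
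\begin{align}
\label{eq:MR}
[h]_{O\times I}\leq C\left(\Vert f\Vert_{L^6(O\times I)}+\Vert h(t_0)\Vert_{\mathcal T(O)}\right),
\end{align}
where $C$ does not depend on $|I|$. Commutators with spatial cut-off functions are of first order. So any solution on $O^+\times I$, where $O\Subset O^+$, satisfies
\begin{align}
\label{eq:loc}
[h]_{O\times I}\leq C\Big(\Vert f\Vert_{L^6(O^+\times I)}+\Vert h(t_0)\Vert_{\mathcal T(O^+)}+|I|^{1/6}\sup_{t\in I}\Vert h(t)\Vert_{C^1(O^+)}\Big).
\end{align}

Let $\LL_*h=\partial_th-\Delta(D\Phi(u_*)h)$ and $h^\ell(x,t)=h(\ell x,\ell^{2+\gamma}t)$. If $\LL_*h=f$, then $\LL_*h^\ell=\ell^{2+\gamma}f^\ell$. From now on, $O=\{\frac12<|x|<2\}$ and $O^+=\{\frac14<|x|<4\}$. By~\eqref{eq:ubounds}, estimate~\eqref{eq:loc} holds for $\LL_*$ with a single constant for all $I\subset(-1,0)$.

For $\mu\in(0,\gamma)$, we consider the spaces $\mathbb Y$ and $\mathbb X$ defined by
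\begin{align*}
\Vert f\Vert_{\mathbb Y}&=\sup_{\ell>0}\ \ell^{2+\gamma+\mu}\Vert f^\ell\Vert_{L^6(\{1/2<\varrho<1\})},\\
\Vert h\Vert_{\mathbb X}&=\sup\ \varrho^\mu\left(|h|+\varrho|\nabla h|\right)+\Vert\varrho^{-\gamma}\nabla^2h\Vert_{\mathbb Y}+\Vert\partial_th\Vert_{\mathbb Y} .
\end{align*}
In the first norm, functions are extended by zero outside of their domain.

\subsection{A right inverse near the singularity}

\begin{lemma}
\label{lem:inner}
There exist $\mu\in(0,\gamma)$ and a bounded linear operator $A_{in}:\mathbb Y\to\mathbb X$, acting on functions on $B_1\times(-1,0)$, such that $\LL_*A_{in}=I$.
\end{lemma}

\begin{proof}
\emph{Step 1: the Cauchy problem.} Let $\mathcal E$ be the space of functions on $\R^2$ with norm
\begin{align*}
\Vert h\Vert_{\mathcal E}=\Vert h\Vert_{\mathcal T(B_2)}+\sup_{\ell\geq1}\Vert h(\ell\,\cdot)\Vert_{\mathcal T(O)} .
\end{align*}
Fix $t'\in(-1,0)$, and let $I_\ell=\ell^{-2-\gamma}(-1,t')$. The Cauchy problem for $\LL_*h=f$ on $\R^2\times(-1,t')$ has a unique solution satisfying
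\begin{multline}
\label{eq:cauchy}
[h]_{B_2\times I_1}+\sup_{\ell\geq1}[h^\ell]_{O\times I_\ell}\\
\leq C(t')\Big(\Vert h(-1)\Vert_{\mathcal E}+\Vert f\Vert_{L^6(B_2\times I_1)}+\sup_{\ell\geq1}\ell^{2+\gamma}\Vert f^\ell\Vert_{L^6(O\times I_\ell)}\Big).
\end{multline}
To see this, consider first a time interval of small length $\epsilon$. We split the data with a dyadic partition of unity. We solve for each piece by~\eqref{eq:MR}, on a larger ball or rescaled annulus, then cut off and sum. The resulting error in the equation is $O(\epsilon^{1/6})$ in the norm of the right-hand side of~\eqref{eq:cauchy}, and a Neumann series removes it. Uniqueness follows from~\eqref{eq:loc}, on the same sets, by absorption. Finitely many such steps cover $(-1,t')$.

\emph{Step 2: the renormalization operator.} Let $t_j=-2^{-j(2+\gamma)}$. Define $\mathcal R:\mathcal E\to\mathcal E$ by $\mathcal Rh_0=h(\cdot/2,t_1)$, where $\LL_*h=0$ and $h(-1)=h_0$. By scaling, $\mathcal R^jh_0=h(2^{-j}\cdot,t_j)$.

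Fix $j$, and apply~\eqref{eq:loc} to $h^\ell$ on $\ell^{-2-\gamma}(-1,t_j)$. Using~\eqref{eq:cauchy} for the last term, we get
\begin{align*}
\Vert h(\ell\,\cdot,t_j)\Vert_{\mathcal T(O)}\leq\big(C+C(t_j)\,\ell^{-(2+\gamma)/6}\big)\Vert h_0\Vert_{\mathcal E},\qquad\ell\geq1,
\end{align*}
with $C$ independent of $j$. So, if $\eta$ is a standard cut-off function at a large enough scale, $\Vert(1-\eta)\mathcal R^j\Vert$ is bounded independently of $j$. The operator $\eta\mathcal R^j$ is compact, by interior $W^{2,1}_q$ estimates with $q>6$.

The essential spectral radius of $\mathcal R$ is therefore at most $1$, and its spectrum outside the closed unit disc is countable. We choose $\mu\in(0,\gamma)$ such that the circle of radius $2^\mu$ does not meet the spectrum. Let $\Pi$ be the spectral projection associated with the exterior of this circle.

\emph{Step 3: choice of the initial data.} Let $\Vert f\Vert_{\mathbb Y}\leq1$, with $f$ extended by zero. If $\LL_*h=f$, then $h_j=h(2^{-j}\cdot,t_j)$ satisfies $h_{j+1}=\mathcal Rh_j+g_j$. Here $g_j$ depends linearly on $f$, and $\Vert g_j\Vert_{\mathcal E}\leq C2^{j\mu}$ by~\eqref{eq:cauchy}. We choose $h_0=-\sum_{i\geq0}\mathcal R^{-i-1}\Pi g_i$, where $\mathcal R$ is inverted on the range of $\Pi$. Then
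\begin{align*}
h_j=\sum_{i<j}\mathcal R^{j-1-i}(I-\Pi)g_i-\sum_{i\geq j}\mathcal R^{j-1-i}\Pi g_i,\qquad\text{and so}\quad\Vert h_j\Vert_{\mathcal E}\leq C2^{j\mu}.
\end{align*}
We define $A_{in}f$ as the restriction of the corresponding solution $h$ to $B_1\times(-1,0)$.

\emph{Step 4: the estimate.} Let $\epsilon\in(0,1)$. Applying~\eqref{eq:cauchy} to $h^{2^{-j}}$, with $t'=t_1$, gives the required bounds in the region $|t|\geq\epsilon\,(|x|/4)^{2+\gamma}$, with a constant $C_\epsilon$. For the remaining region, fix $t'<0$. The number
\begin{align*}
Q=\sup_{\R^2\times(-1,t')}\min(\varrho,1)^\mu\left(|h|+\varrho|\nabla h|\right)
\end{align*}
is finite by~\eqref{eq:cauchy}. For each $\ell>0$, we apply~\eqref{eq:loc} to $h^\ell$ on $I=(-\epsilon,0)\cap\ell^{-2-\gamma}(-1,t')$, if this interval is not empty. Its initial time corresponds to $t=-\min(1,\epsilon\ell^{2+\gamma})$, where $h$ is already controlled. This yields
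\begin{align*}
\min(\ell,1)^\mu\,[h^\ell]_{O\times I}\leq C_\epsilon+C\epsilon^{1/6}Q .
\end{align*}
In particular $Q\leq C_\epsilon+C\epsilon^{1/6}Q$. For $\epsilon$ small, $Q$ is thus bounded independently of $t'$. Letting $t'\to0$ in the last display completes the bound on $\Vert h\Vert_{\mathbb X}$.
\end{proof}

\subsection{Estimates on a bounded domain}
\label{sec:bounds_dom}

Let $\Omega\subset\R^2$ be smooth and bounded. With Corollary~\ref{cor:N} in mind, we allow $\Delta$ to be replaced in~\eqref{eq:SKT} by $\Delta+\mathbf b\cdot\nabla$, where $\mathbf b$ is a smooth vector field on $\overline\Omega$.

After a translation and a parabolic dilation, we may assume that $x_0=0$ and $\overline B_1\subset\Omega$. The substitution $u=M\hat u(x,Mt)$ divides the $d_i$ by $M$, and leaves $\Phi$ and $\Omega$ unchanged. We may therefore assume that $|d|$ is as small as we wish. These reductions modify the reaction coefficients, which are arbitrary anyway.

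Let $\bar u=\eta u_*+(1-\eta)(1,\ldots,1)$, where $\eta\in C_c^\infty(\Omega;[0,1])$ equals $1$ on $B_1$. We work on $\Omega\times(-T,0)$ with $T$ small, we take $\mu$ from Lemma~\ref{lem:inner}, and we include the Neumann condition in the definition of $\mathbb X$. We look for a zero of $F:\mathbb X\to\mathbb Y$, where
\begin{align*}
F_i(h)=\partial_tu_i-(\Delta+\mathbf b\cdot\nabla)\left(d_iu_i+\Phi_i(u)\right)-R_i(u),\qquad u=\bar u+h .
\end{align*}
Smallness comes from the following observation. If $|f|\leq\varrho^{-2-\gamma}$ on $\Omega\times(-T,0)$, then
\begin{align}
\label{eq:small}
\Vert f\Vert_{\mathbb Y}\leq C\sup_{0<\ell\leq C}\ell^\mu\min\left(1,T\ell^{-2-\gamma}\right)^{1/6}=o(1)\qquad\text{as }T\to0 .
\end{align}

\subsubsection{The bound $Y$}

In $B_1$ we have $\partial_t\bar u=\Delta\Phi(\bar u)$, and the other terms of $F(0)$ are $O(\varrho^{-2-\gamma})$, by~\eqref{eq:ubounds} and because $\gamma<1$. Outside $B_1$, $F(0)$ is bounded. By~\eqref{eq:small}, $Y=o(1)$.

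\subsubsection{The operator $A$ and the bound $Z_1$}

Let $\bar\LL h=\partial_th-\Delta(D\Phi(\bar u)h)$. Let $A_{out}$ be the solution operator of the Neumann problem for $\bar\LL$ on $\Omega\setminus\overline B_{1/8}$, with zero data at $t=-T$. We choose $\eta_1\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and a smooth $\eta_2$ equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. We set
\begin{align*}
Af=\eta_1A_{in}\big(f\mathbf 1_{B_{1/2}}\big)+\eta_2A_{out}\big(f\mathbf 1_{\Omega\setminus B_{1/2}}\big).
\end{align*}
By Lemma~\ref{lem:inner} and~\eqref{eq:MR}, $\Vert A\Vert$ is bounded independently of $T$.

The function $\bar\LL Af-f$ consists of first order commutators supported away from $x=0$, so it is bounded pointwise by $C\Vert f\Vert_{\mathbb Y}$. The difference $DF(0)h-\bar\LL h$ consists of the terms $-d_i\Delta h_i$, and of terms bounded pointwise by $C\varrho^{-1-\gamma-\mu}\Vert h\Vert_{\mathbb X}$. Using~\eqref{eq:small}, we can take
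\begin{align*}
Z_1=C_1|d|+o(1),
\end{align*}
where $C_1$ depends only on $\Omega$ and $u_*$.

\subsubsection{The bound $Z_2$}

The map $F$ is quadratic, and
\begin{align*}
|D^2F(h,h')|\leq C\left(|h||\nabla^2h'|+|h'||\nabla^2h|\right)+C\varrho^{-2-2\mu}\Vert h\Vert_{\mathbb X}\Vert h'\Vert_{\mathbb X} .
\end{align*}
Since $\varrho^{-\mu}\leq C\varrho^{-\gamma}$, we can take $Z_2$ independent of $T$.

\subsection{Main results}

\begin{theorem}
\label{th:main}
There is an integer $n_0$ such that, for every $n\geq n_0$ and every small enough $\gamma>0$, there exist coefficients $a_{ij}>0$, $1\leq i,j\leq n$, with the following property. Let $\Omega\subset\R^2$ be a smooth bounded domain, let $x_0\in\Omega$, and let $d_i\geq0$ and $\beta_{ij}\in\R$ be arbitrary. Then there exist $T\in(0,\infty)$ and a positive solution $u\in C^\infty(\overline\Omega\times[0,T))$ of the SKT system~\eqref{eq:SKT} which satisfies~\eqref{eq:rate}. In particular, $u_i(x_0,t)\to\infty$ as $t\to T$, for every $i$.
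\end{theorem}

\begin{proof}
We take the coefficients of Theorem~\ref{th:ss}. We make the reductions of Section~\ref{sec:bounds_dom}, with $C_1|d|\leq1/4$, and let $T\to0$. Theorem~\ref{th:NK} gives a zero $h$ of $F$ with $\Vert h\Vert_{\mathbb X}=o(1)$. Each component of $\bar u$ is comparable to $\varrho^{-\gamma}$, and $|h|\leq o(1)\varrho^{-\gamma}$. For small $T$, each component of $u=\bar u+h$ is thus comparable to $\varrho^{-\gamma}$.

The function $u$ is a positive solution of the Neumann problem, and belongs to $W^{2,1}_6(\Omega\times(-T,t'))$ for all $t'<0$. Hence $u$ and $\nabla u$ are H\"older continuous on these sets, and Schauder theory~\cite{Sol65} shows that $u$ is smooth on $\overline\Omega\times(-T,0)$. We take $u(\cdot,-T/2)$ as initial data, shift time, and undo the reductions.
\end{proof}

\begin{corollary}
\label{cor:N}
Let $N\geq3$, and let $\Omega'$ be a smooth bounded domain whose closure lies in $\R\times(0,\infty)$. With the coefficients $a_{ij}$ of Theorem~\ref{th:main}, and arbitrary $d_i\geq0$ and $\beta_{ij}\in\R$, the SKT system on the smooth bounded domain
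\begin{align*}
\Omega=\left\{(x_1,x')\in\R\times\R^{N-1}:\ (x_1,|x'|)\in\Omega'\right\}
\end{align*}
has a smooth positive solution which becomes unbounded in finite time.
\end{corollary}

\begin{proof}
On functions of $(x_1,x_2)=(x_1,|x'|)$, the Laplacian of $\R^N$ acts as $\Delta+\mathbf b\cdot\nabla$ with $\mathbf b=(0,(N-2)/x_2)$. This field is smooth on $\overline{\Omega'}$, and such a term was included in Section~\ref{sec:bounds_dom}. The proof of Theorem~\ref{th:main} therefore applies on $\Omega'$.
\end{proof}

\appendix
\section*{Appendix}

\section{About the operator $\Delta-L^{-2}b\,\D$}
\label{sec:app}

We prove Lemma~\ref{lem:OU}. We write $\LL=\Delta-L^{-2}b\,\D$ and $\varkappa=1+\log_+(L/m)$. All constants depend only on $C_0$.

\medskip
\emph{Uniqueness.} Let $H$ be bounded, with $\LL H=-\lambda\chi$. Outside $B_2$ and for $\epsilon>0$, the functions $\pm H-\epsilon\log r$ are subsolutions which tend to $-\infty$. Hence $H$ attains its supremum and its infimum in $\overline B_2$. Since $\lambda\chi$ has a sign, the strong maximum principle shows that $H$ is constant, and then $\lambda=0$.

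\medskip
\emph{Scales below $L$.} Let $\Vert g\Vert_\Y\leq1$ and $\lambda_1=\int_{B_L}g=O(\log L)$. Let $H_1$ be the logarithmic potential of $\rho=g\mathbf 1_{B_L}-\lambda_1\chi$. On $B_4$ we have $|\nabla H_1|\leq C\log L$. For $r=|y|\geq4$, we use $\int\rho=0$ to write
\begin{align*}
\nabla H_1(y)=\frac1{2\pi}\int\Big(\frac{y-y'}{|y-y'|^2}-\frac y{|y|^2}\Big)\rho(y')\,dy' .
\end{align*}
The region $|y'|\leq r/2$ contributes at most $C(r+\log L)/r^2$, and the rest at most $C\varkappa/r$. Thus $m|\nabla H_1|\leq C\varkappa$ everywhere. Since $H_1$ has mean zero on the circles of radius $r\geq L$, we also get $|H_1|\leq C$ for $r\geq L$.

Let $\eta$ be a radial nonincreasing cut-off function at scale $L$, equal to $1$ on $B_L$ and to $0$ outside $B_{2L}$. Then $g_1=g-\lambda_1\chi-\LL(\eta H_1)$ satisfies $|g_1|\leq CL^{-2}\varkappa$ in $B_{2L}$, and $|g_1|\leq r^{-2}$ outside.

Next, let $H_0$ be the radial function which vanishes outside $B_{2L}$ and satisfies $H_0'=\eta\mm/(2\pi r)$. Then
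\begin{align*}
\LL H_0=\chi-g_0,\qquad g_0=-\frac{\eta'}{2\pi r}+\frac{b\,\eta\,\mm}{4\pi L^2}.
\end{align*}
If $\LL H_2=g_1-\lambda_2g_0$, then $H=\eta H_1-\lambda_2H_0+H_2$ and $\lambda=\lambda_1+\lambda_2$ solve $\LL H=g-\lambda\chi$.

\medskip
\emph{Scale $L$.} In the variable $\xi=y/L$, the equation for $H_2$ becomes
\begin{align}
\label{eq:scaled}
\Delta H_2-\hat b\,\D H_2+\lambda_2\hat g_0=\hat g_1 .
\end{align}
Here $C_0^{-1}\leq\hat b\leq C_0$, $0\leq\hat g_0\leq C\mathbf 1_{B_2}$, and $\hat g_0\geq C^{-1}$ on $B_1\setminus B_{1/2}$. The function $\hat g_1$ is bounded in $L^4(B_2)$, and $|\hat g_1|\leq|\xi|^{-2}$ outside $B_2$.

We first solve~\eqref{eq:scaled} on $B_M$, $M\geq12$, with a Neumann condition and with $H_2(0)=0$. This problem for $(H_2,\lambda_2)\in W^{2,4}\times\R$ has index $0$. It is injective by the strong maximum principle and Hopf's lemma, hence solvable. Comparison with $C_0(\frac14-|\xi|^{-2})$ on $B_M\setminus B_2$ gives
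\begin{align}
\label{eq:barrier}
\min_{\overline B_2}H_2-C_0\leq H_2\leq\max_{\overline B_2}H_2+C_0\qquad\text{on }B_M .
\end{align}

We claim that $\sup_{B_2}|H_2|+|\lambda_2|\leq C$. Otherwise, take a sequence of such problems along which this quantity tends to infinity, and divide by it. By interior $W^{2,4}$ estimates, a subsequence converges in $C^1(\overline B_4)\times\R$, while $\hat b$ and $\hat g_0$ converge weakly-$*$. The limit is a nonzero solution of~\eqref{eq:scaled} on $B_4$ with $\hat g_1=0$ and $H_2(0)=0$. By~\eqref{eq:barrier}, it attains its maximum and its minimum in $\overline B_2$. The strong maximum principle gives $H_2=0$ and $\lambda_2=0$, a contradiction.

Letting $M\to\infty$, we obtain a solution of~\eqref{eq:scaled} on $\R^2$, with $|H_2|+|\lambda_2|\leq C$, and with $|\nabla_\xi H_2|\leq C$ on $B_{10}$. In the original variable, we have shown that
\begin{align}
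\label{eq:rough}
|\lambda-\lambda_1|\leq C,\qquad m|\nabla H|\leq C\varkappa\ \text{ on }B_{10L},\qquad|H|\leq C\ \text{ outside }B_L .
\end{align}
In particular, $|H|\leq C\log^2L$ and $L^{-2}\int_{B_L}|\D H|\leq C$.

\medskip
\emph{H\"older bounds.} For $|y|\leq5L$, the function $H(y+m(y)\,\cdot)-H(y)$ solves an elliptic equation on $B_{1/2}$ with uniformly Lipschitz coefficients. By~\eqref{eq:rough} and the Schauder estimate, its $C^{2,1/2}(B_{1/4})$ norm is at most $C\varkappa(y)$. Since $L^{-2}m^2\varkappa\leq C$ in this region, this gives the corresponding part of the bound on $\Vert H\Vert_L$.

For $|y|\geq5L$, consider $h(x,t)=H(Lx/\sqrt{-t})$ on $\{1<|x|<8\}\times(-1,0)$. It is bounded by $C$, and solves
\begin{align*}
\Delta h-b\big(Lx/\sqrt{-t}\big)\,\partial_th=\frac{L^2}{-t}\,g\big(Lx/\sqrt{-t}\big).
\end{align*}
The coefficient and the right-hand side are bounded in $C^{1/2}$ with respect to $x$, uniformly in $t$. For scalar uniformly parabolic equations, these assumptions give an interior $C^{2,1/2}$ bound in $x$, uniformly in $t$, with no regularity in time required~\cite{Bra69}. We apply it on $\{2<|x|<4\}\times(-\frac12,0)$, and get $\Vert H(y+m(y)\,\cdot)\Vert_{C^{2,1/2}(B_{1/4})}\leq C$. The bound on $L^{-2}\D H=(\Delta H-g)/b$ follows.

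Finally, subtracting the constant $H(0)=O(\log^2L)$ preserves~\eqref{eq:OU}. \qed

\end{document}
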